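\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\De}{\Delta}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\tf}{\tilde f}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Proof}{{\it Proof. }}
\newcommand{\QED}{{\hfill $Q.E.D.$}\medskip}

\begin{document}

\title{Limits of Projective Oka Manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Oka property is not closed in smooth families of
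projective manifolds. The classical examples of this phenomenon are
non K\"ahler surfaces of class VII.

More precisely, we construct a smooth projective family of simply connected
threefolds $X_t$ over a disk, such that $X_t$ is an Oka manifold for each
$t \neq 0$, while all the entire curves in $X_0$ lie in the fibres of a
morphism onto $\PP^1$.

The threefolds are elliptic fibrations over rational surfaces. For $t\neq 0$
they contain a Zariski open set which is an \'etale image of $\C^3$,
and we prove that this suffices for the Oka property.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the behaviour of holomorphic flexibility under
specialization of projective manifolds. We start by recalling the two
notions of flexibility which we shall use.

\begin{df}
Let $X$ be a connected complex manifold.
\begin{itemize}
\item $X$ is an {\bf Oka manifold} if each holomorphic map to $X$, defined near a
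compact convex set $K \subset \C^n$, is a uniform limit on $K$ of entire
maps $\C^n \to X$.
\item $X$ is {\bf dominable at} $x$ if there is an entire map $G : \C^N \to X$
with $G(0)=x$ and $dG_0$ surjective. It is {\bf strongly dominable} if this
holds for all $x \in X$.
\end{itemize}
\end{df}

By a theorem of Forstneri\v c (\cite{f06}), which builds on the work of
Grauert and Gromov, the Oka manifolds are precisely the targets for which the
Oka principle with approximation holds. They include the complex tori and the
smooth toric varieties (cf. \cite{fbook}) and, by the recent preprint
\cite{oai}, all the K3 surfaces.

The Oka property is in a sense opposite to Kobayashi hyperbolicity. Since the
latter is an open condition for compact manifolds, it is natural to ask
whether the former is a closed one. L\'arusson (\cite{lar}) studied this
problem, and proved that the Oka fibres of a family form a $G_\delta$ set.
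Forstneri\v c and L\'arusson (\cite{f-l}) then gave a negative answer, using
degenerations of surfaces of class VII due to Dloussky.

These surfaces are not K\"ahler, and the obstruction lives on their infinite
cyclic covering. They leave open the following

\medskip
{\bf Main Question:} is a smooth projective limit of projective Oka manifolds
again an Oka manifold? Does it at least contain a Zariski dense entire curve?
\medskip

There were reasons to expect a positive answer, at least to the second part.
A projective Oka manifold is special in the sense of Campana
(\cite{cam}, \cite{c-w}). The conjectures of \cite{cam} predict that
specialness is stable under specialization, and that special manifolds contain
dense entire curves.

The answer to both parts is however negative.

\begin{teo}\label{main}
There is a smooth projective morphism $\X \to T$ onto a disk, whose fibres
$X_t$ are simply connected threefolds, such that

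(1) $X_t$ is an Oka manifold for each $t \neq 0$;

(2) there is a surjective morphism $\pi : X_0 \to \PP^1$ such that any two points
lying in different fibres have positive Kobayashi pseudodistance.

In particular, each entire curve in $X_0$ is contained in a fibre of $\pi$,
and $X_0$ is not an Oka manifold.
\end{teo}

Taking the product with $\PP^{n-3}$ we get

\begin{cor}
For each $n \geq 3$, the Oka property is not closed in smooth projective
families of simply connected manifolds of dimension $n$.
\end{cor}

The geometric input is quite elementary.

\medskip
{\bf Main Observation:} let a fibre of a ruled surface contain a component $A$ of
multiplicity $1$ meeting a component $C$ of multiplicity $2$, and blow up a
point which moves on $A$. The exceptional curve has in general multiplicity
$1$, but it has multiplicity $3$ when the point reaches $A \cap C$. The strict
transform of $A$ stays smooth and irreducible throughout.
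\medskip

Over such a family of surfaces we put an elliptic fibration which has multiple
fibres along all the other reduced components. For $t=0$ the resulting
threefold has nowhere reduced fibres over $\PP^1$, whereas for $t \neq 0$ the
exceptional curves leave room for entire maps.

To pull back an elliptic surface with a multiple fibre is an idea of Bogomolov
and Tschinkel (\cite{b-t}). The role of nowhere reduced fibres which are not
divisible was brought out by Campana (\cite{cam}, cf. also \cite{bcjw}).

It is then easy to see that for $t \neq 0$ a Zariski open set of $X_t$ is
strongly dominable. The larger part of the work consists in passing from this
to the Oka property, by means of the following criterion.

\begin{teo}\label{criterion}
Let $X$ be a connected complex manifold of dimension $d \geq 2$, and let
$X^0 \subset X$ be the complement of a proper closed analytic subset (possibly
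empty). If $X^0$ is strongly dominable, then $X$ is an Oka manifold.
\end{teo}

Kusakabe's localization theorem (\cite{kus}) requires a covering of $X$ by
Zariski open sets which are already known to be Oka, and we do not have such a
covering at our disposal. We give therefore a complete proof of Theorem
\ref{criterion}. It combines Forstneri\v c's gluing of sprays (\cite{f07}) with
shears $(z,w) \mapsto (z + (w/r)^N, w)$, of the kind used to construct
Fatou--Bieberbach domains in \cite{d-e}, \cite{ste}, \cite{glo}.

\section{A family of ruled surfaces}\label{surfaces}

Let $(u,y)$ be affine coordinates on $\PP^1 \times \PP^1$, and fix five distinct
points $u_1, \dots , u_5 \in \C$. Set
$$ Z_0 := \{y=0\}, \quad Z_\infty := \{ y = \infty\}, \quad
F := \{u = \infty\}, \quad A_i := \{u = u_i\}.$$
We denote strict transforms by the same letters. For $t \in \C$ let $S_t$ be
the surface obtained by blowing up successively, for each $i$,
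\begin{itemize}
\item the point $A_i \cap Z_0$, with exceptional curve $B_i$;
\item the point $A_i \cap B_i$, with exceptional curve $C_i$;
\item the point of $A_i$ where $y=t$, with exceptional curve $D_i$.
\end{itemize}
For $t=0$ the last point is $A_i \cap C_i$. The $S_t$ form a smooth projective
family $\SSS \to \C$, and on each of them $A_i^2=-3$, $B_i^2=-2$. The fibre of
$u : S_t \to \PP^1$ over $u_i$ is
\begin{equation}\label{fibre}
A_i + B_i + 2C_i + D_i \quad (t \neq 0), \qquad
A_i + B_i + 2C_i + 3D_i \quad (t = 0).
\end{equation}
For an integer $m>0$ consider the divisor
$$ \Ga := 3 Z_\infty + 2 Z_0 + \sum_i (A_i + B_i) + mF .$$
Its support has simple normal crossings relative to the $t$-line. Among the
other components of $\Ga$, the curve $A_i$ meets only $Z_\infty$, and $B_i$ meets
only $Z_0$. Hence $\Ga \cdot A_i = \Ga \cdot B_i = 0$.

\begin{lem}\label{free}
For $m \gg 0$ the linear system $|\Ga|$ on $S_0$ is base point free, and
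$H^1(S_0, \hol(\Ga))=0$.
\end{lem}

\Proof
On $S_0$ we have $\Ga \cdot C_i = \Ga \cdot D_i = 1$, so $\Ga$ is nef relative
to $u$. For $t=0$ the three blow ups over $u_i$ are toric with respect to the
coordinates $(u-u_i,y)$. A relatively nef divisor on a toric variety, proper
over the affine line, is globally generated and has no higher cohomology
(\cite{cls}, Chapters 6 and 9). Thus $\hol(\Ga - mF)$ is relatively generated,
with $R^1u_*=0$. It suffices to twist its direct image by $\hol_{\PP^1}(m)$,
$m \gg 0$.
\QED

We fix such an $m$. The next two lemmas show the difference between $t=0$ and
$t \neq 0$.

\begin{lem}\label{six}
Let $\gamma$ be a germ of holomorphic section of $S_0 \to \PP^1$ at $u_i$, not
contained in $\Ga$. Then the intersection number $\gamma \cdot \Ga$ is not
divisible by $6$, and $\gamma(u_i) \in A_i \cup B_i$.
\end{lem}

\Proof
$\gamma$ has intersection number $1$ with the fibre. By (\ref{fibre}) it meets
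transversally either $A_i$ or $B_i$. In the first case
$\gamma \cdot \Ga = 1 + 3\,\gamma \cdot Z_\infty$, and in the second
$\gamma \cdot \Ga = 1 + 2\, \gamma \cdot Z_0$.
\QED

\begin{lem}\label{chart}
For $t \neq 0$ there are a Zariski open set $S^0_t \subset S_t \setminus \Ga$
and a surjective local biholomorphism $\C^2 \to S^0_t$. Moreover
$u : S^0_t \to \C$ is a surjective submersion.
\end{lem}

\Proof
Let $S^0_t$ be the blow up of $\C \times \C^*$ at the points $(u_i,t)$, minus the
curves $A_i$. Set $a(u) := \prod_i (u-u_i)$ and $y = t + a(u)x$. Then
$$ S_t^0 = \{ (u,x) \in \C^2 \mid t + a(u) x \neq 0 \}.$$
The required map is
$(u,\xi) \mapsto \big(u,\ t\,(e^{a(u)\xi}-1)/a(u)\big)$. Its Jacobian is
$t e^{a(u)\xi} \neq 0$. It is onto since $y = te^{a(u)\xi}$ where $a(u) \neq 0$,
and $x = t\xi$ where $a(u)=0$.
\QED

\section{Elementary properties of thickenings and shears}

In this section $X$ is a complex manifold of dimension $d$, endowed with a complete
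Riemannian distance. We use the maximum norm on $\C^n$. We write $\De_r$ for the
open disk of radius $r$, and $\De := \De_1$. A {\bf box} is a product of non empty
compact convex subsets of $\C$. A {\bf sector} is a set
$\{ |w| > M, \ |\arg w - \varphi| < \vartheta\}$ with $0< \vartheta < \pi$.

We shall use the following three results.

\begin{itemize}
\item[(A)] (Arakelian, cf. \cite{gai}.) Let $E \subset \C$ be closed, with
$\PP^1 \setminus E$ connected and locally connected at $\infty$. Then each
continuous function on $E$, holomorphic in the interior, is a uniform limit on
$E$ of entire functions.
\item[(B)] (Grauert--Lieb, Henkin, cf. \cite{ran}.) On a bounded strongly convex
domain with smooth boundary, the equation $\bar\partial h = \omega$, for bounded smooth
$\bar\partial$-closed $(0,1)$-forms $\omega$, has a linear solution operator which
is bounded for the sup norms.
\item[(C)] (\cite{f06}.) Let $X$ be Oka, let $M$ be a Stein manifold, and let $K \subset M$ be
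compact and holomorphically convex. Then each continuous map $M \to X$, holomorphic near
$K$, is a uniform limit on $K$ of holomorphic maps $M \to X$.
\end{itemize}

Let $f$ be a holomorphic map to $X$, defined near a compact convex set
$K \subset \C^n$. A {\bf thickening} of $f$ is a holomorphic map
$\tf : U \times \De^d \to X$, where $U$ is a neighbourhood of $K$, such that
$\tf(z,0)=f(z)$ and each $\tf(z,\cdot)$ is injective.

Thickenings always exist (cf. \cite{fbook}). In fact, over a convex neighbourhood of $K$
the bundle $f^*T_X$ is trivial, and the graph of $f$ has a Stein neighbourhood
by Siu's theorem. One extends a frame of $f^*T_X$ to vertical vector fields on this
neighbourhood, composes their flows, and then shrinks and rescales.

The next lemma is a form of the gluing lemma of \cite{f07}. We give the proof
in order to make clear that nothing is required of the shape of the two open sets.

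\begin{lem}\label{patch}
Let $\tf : U \times \De^d \to X$ be a thickening, and let $L \subset U$ be compact.
Let $\Omega \subset \C^n$ be a domain as in (B), let $V^+, V^-$ be
relatively open sets covering $\Ob$, and set $\Omega^\pm := V^\pm \cap \Omega$.
Let $\Phi : \Omega \to \C^n$ be holomorphic, with
$\Phi(\Omega^+ \cap \Omega^-) \subset L$.

Then, given $0<\rho<1$ and $\e>0$, there is $\eta>0$ with the following property.
Assume that $g^\pm : \Omega^\pm \times \De^d_\rho \to X$ are holomorphic, and
that both are $\eta$-close to $\tf(\Phi(z),v)$ for $z \in \Omega^+\cap\Omega^-$.
Then there is a holomorphic map $g : \Omega \times \De^d_{\rho/2} \to X$ such that
$$ g(z,v) = g^\pm(z, \alpha^\pm(z,v)) \quad \text{for } z \in \Omega^\pm,$$
where $\alpha^\pm$ is holomorphic and $|\alpha^\pm(z,v)-v|<\e$.
\end{lem}

\Proof
Set $O := \Omega^+ \cap \Omega^-$. For $\eta$ small we can write
$g^\pm(z,v) = \tf(\Phi(z), \beta^\pm(z,v))$ over $O$, with $\beta^\pm$ holomorphic
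and uniformly close to $v$. Inverting $\beta^-(z,\cdot)$ we obtain
$$ g^+(z,v) = g^-(z, v + b(z,v)) \quad \text{on } O \times \De^d_{3\rho/4},$$
where $b$ is holomorphic and its sup norm $\|b\|$ tends to $0$ with $\eta$.

Choose a smooth function $\kappa$ equal to $0$ near $\Ob \setminus V^+$ and to $1$ near
$\Ob \setminus V^-$. Let $c$ be a bounded holomorphic function on $O$. The form
$c \,\bar\partial\kappa$, extended by zero, is smooth, bounded and $\bar\partial$-closed on
$\Omega$. Let $h_c$ be the solution given by (B), and set
$$ P^- c := \kappa c - h_c, \qquad P^+c := (\kappa -1)c - h_c .$$
These are bounded linear operators $H^\infty(O) \to H^\infty(\Omega^\pm)$, and
$P^-c - P^+c = c$ on $O$.

Let $v \in \De^d_{\rho/2}$. If $\|b\|$ is small, Cauchy's estimates show that
$c \mapsto b(\cdot, v + P^+c)$ is a contraction of the closed ball of radius $\|b\|$ in
$H^\infty(O)^d$. Its fixed point $c_v$ depends holomorphically on $v$, being the
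uniform limit of the iterates. The maps $\alpha^\pm := v + P^\pm c_v$ satisfy
$\alpha^- = \alpha^+ + b(\cdot,\alpha^+)$ over $O$, so the two definitions of
$g$ agree.
\QED

The aim of the next two lemmas is to cut an arbitrarily large ball in two pieces,
in such a way that their overlap is sent near a given real hyperplane section of
a box.

\begin{lem}\label{shears}
Let $\theta_1 : \C \to [-1,1]$ be continuous, and equal to $1$ on a sector. Let
$R>1$, $\e>0$, and let $K \subset \De_R \times \De^{n-1}$ be compact. Then there are an
entire map $\Psi = (\Psi_1, \dots, \Psi_n) : \C^n \to \C^n$ and a continuous function
$\theta : \Db_R^{\,n} \to [-1,1]$ such that

i) $|\Psi - \mathrm{id}| < \e$ on $K$;

ii) if $z \in K$, or if $\theta(z)<1$, then $\Psi(z) \in \C \times \Db^{\,n-1}$ and
$\theta(z) = \theta_1(\Psi_1(z))$.
\end{lem}

\Proof
Fix $r<1$ such that $K \subset Q := \De_R \times \De_r^{n-1}$. For $1 \leq j \leq n$
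set
$$ Q_j := \Db_R^{\,j-1} \times \C \times \Db^{\,n-j} \supset Q ,$$
and view $\theta_1$ as a function on $Q_1$. Assume that we have a continuous function
$\theta_j : Q_j \to [-1,1]$, $j<n$, which equals $1$ whenever $z_j$ lies in a certain
sector $\Sigma_j$. We construct a function $\theta_{j+1}$ of the same kind.

Choose a sector $\Sigma$ whose closure lies in $\Sigma_j \setminus \Db_{R+1}$, and
set $E := \C \setminus \Sigma$.

\medskip
{\bf Claim:} for each $\delta>0$ there is an entire function $\chi$ such that
$|\chi -1|<\delta$ on $\Db_{R+1}$, while on $E$ we have $|\chi| \leq 1+\delta$ and
$\chi(w) = O(1/|w|)$.
\medskip

{\em Proof of the claim.} After a rotation, $\Sigma$ contains a real half line
$[a,+\infty)$. For $c>0$ the function $h(w) := \exp(-c\,(a-w)^{1/4})$ is holomorphic
outside this half line, and $|h(w)| \leq \exp(-c|a-w|^{1/4}/\sqrt2)$. For $c$ small,
$|h-1|<\delta/2$ on $\Db_{R+1}$. By (A) there is an entire function $k$ with
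$|k(w) - wh(w)| < \delta/4$ on $E$. Set $\chi(w) := (k(w)-k(0))/w$. Then
$|\chi - h| \leq \delta/(2|w|)$ on $E$, and $|\chi-h| \leq \delta/2$ on $\Db$ by the
maximum principle. This proves the claim.

\medskip
Take $\delta$ with $r(1+\delta)<1$. Let $\Psi^{(j)}$ be the entire map which replaces
the two coordinates $(z_j,z_{j+1})$ by
$$ \big(w, \ \chi(w)\, z_{j+1}\big), \qquad w := z_j + (z_{j+1}/r)^N ,$$
and leaves the others unchanged. If $z \in Q_{j+1}$ and $w \in E$, then
$$ |\chi(w) z_{j+1}| \leq r\, (|w|+R)^{1/N} |\chi(w)| .$$
By the claim, for $N \gg 0$ the right hand side is at most $1$ on the whole of $E$.
Therefore $\Psi^{(j)}(z) \in Q_j$ for these $z$.

We define $\theta_{j+1}$ on $Q_{j+1}$ as $\theta_j \circ \Psi^{(j)}$ where $w \in E$, and
as $1$ where $w \in \overline\Sigma$. These two sets are closed and the definitions
agree on their intersection, so $\theta_{j+1}$ is continuous. Note that
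$\theta_{j+1}(z) = \theta_j(\Psi^{(j)}(z))$ whenever $\Psi^{(j)}(z) \in Q_j$, and that
$\theta_{j+1}(z)=1$ otherwise. If $z_{j+1}$ lies in a suitable sector $\Sigma_{j+1}$, then
$w \in \Sigma$ for all $|z_j| \leq R$. This completes the inductive step.

Set $\theta := \theta_n$ and $\Psi := \Psi^{(1)} \circ \dots \circ \Psi^{(n-1)}$. Then ii)
holds where $\theta<1$. Choosing at each step first $\delta$ small and then $N$ large, we
make $\Psi^{(j)}$ arbitrarily close to the identity on a fixed compact neighbourhood of
$K$ in $Q$.  The successive images of $K$ then stay in $Q$, which gives i) and the
remaining part of ii).
\QED

\begin{lem}\label{wall}
Let $\Pi = K_1 \times \dots \times K_n$ be a box. Let $\Pi^\pm$ be the two boxes obtained
by cutting $K_1$ along a real line $\Lambda$ which meets it, and let $U^\pm$ be open
neighbourhoods of $\Pi^\pm$. Given a Euclidean ball $\Omega \supset \Pi$ and $\e>0$, there are
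an entire map $\Phi : \C^n \to \C^n$ and relatively open sets $V^\pm$ covering $\Ob$, such
that $|\Phi - \mathrm{id}|<\e$ on $\Pi$ and
$$ \Phi(V^+ \cap V^-) \subset U^+ \cap U^-, \qquad
\Phi(V^\pm \cap \Pi) \subset U^\pm .$$
\end{lem}

\Proof
We may assume that $\Lambda$ is the imaginary axis, and that
$\Pi^\pm = \Pi \cap \{\pm \re z_1 \geq 0\}$. Set $I := K_1 \cap \Lambda$. Choose $\delta>0$
such that $U^\pm$ contains the $\delta$-neighbourhood of $\Pi^\pm$; we may assume
$\e<\delta/2$. Choose $\delta'>0$ such that the points of $\Pi$ with
$\pm\re z_1 > -2\delta'$ lie within $\delta/2$ of $\Pi^\pm$.

For $i \geq 2$ there are polynomials $p_i,q_i$ such that $p_i(K_i) \subset \De$, that
$q_i(\Db)$ lies in the $\delta$-neighbourhood of $K_i$, and that
$|q_i \circ p_i - \mathrm{id}|<\e/2$ on $K_i$. To get them, map that neighbourhood
conformally onto a disk of radius slightly larger than $1$, and approximate this map and
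its inverse by Runge's theorem.

For $i=1$ let $p_1$ be the identity. Apply (A) on $K_1 \cup \Lambda$ to the function
which is the identity on $K_1$ and the nearest point projection onto $I$ on $\Lambda$. We
obtain an entire function $q_1$ with $|q_1 - \mathrm{id}|<\e/2$ on $K_1$ and
$\operatorname{dist}(q_1, I)<\delta$ on $\Lambda$. The last inequality still holds on
$\{|\re w| \leq \tau(\im w)\}$, for some continuous function $\tau : \R \to (0,\delta']$. Put
$$ \theta_1(w) := \max\big(-1, \ \min(1, \ \re w/\tau(\im w))\big).$$

Let $p, q$ be the product maps, and take $R>1$ with $p(\Ob) \subset \De_R^n$. Apply Lemma
\ref{shears} to $K := p(\Pi)$, and set
$$ \Phi := q \circ \Psi \circ p, \qquad V^+ := \{\theta \circ p > -1\}, \qquad
V^- := \{\theta \circ p<1\}.$$
We take $\Psi$ so close to the identity on $K$ that $|\Psi - \mathrm{id}|<\delta'$ there,
and that $|\Phi-\mathrm{id}|<\e$ on $\Pi$.

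If $z \in V^+\cap V^-$, then $\Psi(p(z)) \in \{|\theta_1|<1\} \times \Db^{\,n-1}$. Hence
$\Phi(z)$ lies within $\delta$ of $I \times K_2 \times \dots \times K_n = \Pi^+ \cap \Pi^-$.

If $z \in V^\pm \cap \Pi$, then $\pm \re \Psi_1(p(z)) > -\delta'$, so that
$\pm \re z_1 > -2\delta'$. Hence $\Phi(z)$ lies within $\delta$ of $\Pi^\pm$.
\QED

\section{Proof of the main theorems \ref{criterion} and \ref{main}}

\Proof of THEOREM \ref{criterion}.

In the first two steps we treat the case $X^0=X$.

\medskip
Step I) {\em If $X$ is strongly dominable, each holomorphic map $f$ to $X$, defined near a
box $\Pi \subset \C^n$, is a uniform limit on $\Pi$ of entire maps.}

\medskip
It suffices to approximate $f$ by maps defined on an arbitrary given ball. Indeed, we can
then repeat this along an exhaustion of $\C^n$ by closed polydisks, with summable errors.

Fix a thickening $\tf : U \times \De^d \to X$. Call a box $\Pi' \subset \Pi$ {\bf good} if
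there are a neighbourhood $U' \Subset U$ of $\Pi'$ and a number $0<\rho<1$ such that, for each
ball $\Omega \supset U'$, the map $\tf$ is a uniform limit on $U' \times \De^d_\rho$ of
holomorphic maps $\Omega \times \De^d_\rho \to X$. We want to show that $\Pi$ is good.

Let $z \in \Pi$. By assumption there is an entire map $G : \C^N \to X$ having a holomorphic
right inverse near $f(z)$. So $\tf = G \circ h$ near $(z,0)$, and we can approximate $h$ by its
Taylor polynomials. Thus all the boxes in a small neighbourhood of $z$ are good. By repeated
bisection of the factors, it is then enough to prove that a box is good if the two parts into
which it is cut by a real line in one factor are good.

Let $U^\pm$ and $\rho$ serve for the two parts. Enlarge the box slightly to a box $\Pi'$
containing it in its interior, in such a way that the two parts of $\Pi'$ still lie in
$U^\pm$. Given a ball $\Omega \supset \Pi'$ and $\e>0$, we make the following choices, in this
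order.
\begin{itemize}
\item We take $\Phi$ and $V^\pm$ from Lemma \ref{wall}, applied to $\Pi'$.
\item We take $\eta<\e$ from Lemma \ref{patch}, with $L := \overline{U^+ \cap U^-}$.
\item We take a ball $\Omega'$ containing $\Phi(\Ob)$ and $U^\pm$, and holomorphic maps
$G^\pm : \Omega' \times \De^d_\rho \to X$ which are $\eta$-close to $\tf$ on
$U^\pm \times \De_\rho^d$.
\end{itemize}
Lemma \ref{patch} applies to $g^\pm(z,v) := G^\pm(\Phi(z),v)$, and it yields a map
$g : \Omega \times \De^d_{\rho/2} \to X$. For $z \in \Pi' \cap V^\pm$ we have
$\Phi(z) \in U^\pm$, so that $g(z,v)$ is $\eta$-close to $\tf(\Phi(z),\alpha^\pm(z,v))$. As
$\e \to 0$, the maps $g$ converge therefore uniformly to $\tf$ on
$\Pi' \times \De^d_{\rho/2}$. Hence our box is good.

\medskip
Step II) {\em If $X$ is strongly dominable, then $X$ is Oka.}

\medskip
Say that a holomorphic map to $X$, defined near a compact convex set, {\bf factors} if near
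this set it equals $G \circ h$, with $h$ holomorphic and $G : \C^N \to X$ entire. By the
Oka--Weil theorem, such a map is a uniform limit of entire maps on a fixed neighbourhood of
the set.

A map $f$ defined near a box factors. In fact, by Step I) a thickening $\tf$ is arbitrarily close to
an entire map $G$ on $\Pi' \times \Db_{1/2}^{\,d}$, where $\Pi'$ is a slightly larger box. We can
then solve the equation $G(z,v)=f(z)$ for $v$ as a holomorphic function of $z$.

We prove by induction on $k$ the following statement.

\medskip
$(*_k)$ {\em If $P$ is a compact convex polytope of real dimension at most $k$ in a complex
affine space, and $\Pi$ is any box, then each holomorphic map defined near $P \times \Pi$
factors.}
\medskip

This suffices, since a compact convex set has a basis of neighbourhoods which are polytopes.
The case $k=0$ was just treated.

Let $P$ have dimension $k>0$. In suitable complex affine coordinates, its real affine hull is
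$\C^a \times \R^b \times \{0\}$. Inside this hull, $P$ is contained in a box $P_0$ which is a
product of rectangles, segments and points. Cutting along the facets of $P$ we get
$$ P_0 \supset P_1 \supset \dots \supset P_s = P, \qquad
P_i = P_{i-1} \cap \{\re \lambda_i \leq 0\}.$$
Here $\lambda_i$ is a complex affine function, and the polytope
$E_i := P_{i-1} \cap \{\re\lambda_i=0\}$ has dimension less than $k$. The assertion holds for
$P_0$. We assume it for $P_{i-1}$ (and all $\Pi$), and prove it for $P_i$.

Let $f$ be defined near $P_i \times \Pi$, with thickening $\tf : U \times \De^d \to X$. By
$(*_{k-1})$, the map $\tf$ factors near $E_i \times \Pi \times \Db^{\,d}_{1/2}$. So it is a
uniform limit of entire maps on $W \times \De^d_{1/2}$, for some neighbourhood $W \subset U$ of
$E_i \times \Pi$. Choose a smoothly bounded strongly convex neighbourhood $\Omega$ of
$P_{i-1} \times \Pi$, and $\delta>0$, so small that
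$$ \Ob \cap \{\re\lambda_i \leq \delta\} \subset U, \qquad
L := \Ob \cap \{|\re\lambda_i| \leq \delta\} \subset W.$$
Apply Lemma \ref{patch} with $\rho=1/2$, $\Phi = \mathrm{id}$,
$V^\pm = \{\pm \re\lambda_i > -\delta\}$ and $g^- = \tf$, taking for $g^+$ a close entire
approximation of $\tf$. We get $g : \Omega \times \De^d_{1/4} \to X$ with
$g(z,v) = \tf(z,\alpha^-(z,v))$ for $z \in \Omega^-$.

Since $\alpha^-$ is close to $v$, there is a holomorphic map $\beta : \Omega^- \to \De^d_{1/8}$
with $\alpha^-(z,\beta(z))=0$. Thus $f(z) = g(z,\beta(z))$ near $P_i \times \Pi$. But $g$ factors
near $P_{i-1} \times (\Pi \times \Db^{\,d}_{1/8})$ by our assumption, whence $f$ factors.

\medskip
Step III) {\em The general case.}

\medskip
By Step II), $X^0$ is Oka, and it suffices to show that $X$ is dominable at each point $x$.

Call $(f,\Pi,j)$ {\bf admissible} if $\Pi = \prod_i \Db_{r_i} \subset \C^d$, if $f$ is a
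holomorphic map to $X$ defined near $\Pi$, and if $f(\Pi \cap \{|z_j|=r_j\}) \subset X^0$.
There is an admissible triple $(f,\Pi,1)$ where $f$ is a chart with $f(0)=x$. Indeed, choose the
first axis not contained in $X \setminus X^0$, then a small circle on it lying in $X^0$, and
then small radii $r_2, \dots, r_d$.

\medskip
{\bf Claim:} given an admissible $(f,\Pi,j)$, an index $k \neq j$ and a large $R$, let $\Pi'$ be
obtained from $\Pi$ by replacing both $r_j$ and $r_k$ by $R$. Then there is an admissible
$(f',\Pi',k)$ with $f'$ arbitrarily close to $f$ on $\Pi$.
\medskip

Granting the claim, we let the index run cyclically through $1, \dots, d$, with $R \to \infty$
and with summable errors. In the limit we obtain an entire map which is arbitrarily close to the
initial chart. It is then a local biholomorphism at some point mapping to $x$, as required.

\medskip
{\em Proof of the claim.} Say $j=1$, $k=2$. Take a thickening $\tf : U \times \De^d \to X$. For
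small $\delta,\rho>0$, the set $U$ contains $\prod_i \Db_{r_i+\delta}$, and $\tf$ maps
$L \times \Db^{\,d}_\rho$ into $X^0$, where
$$ L := \{ r_1-\delta \leq |z_1| \leq r_1+\delta\} \times \prod_{i\geq 2} \Db_{r_i+\delta}.$$
The compact set $L \times \Db_\rho^{\,d}$ is holomorphically convex in
$M := \C^* \times \C^{2d-1}$, and $M$ retracts onto arbitrarily small neighbourhoods of it. By
(C), $\tf$ is a uniform limit on this set of holomorphic maps $G : M \to X^0$.

Let $R > \max(r_1,r_2)+\delta$. Let $\Omega$ be a smoothly bounded strongly convex neighbourhood
of $\Pi'$ whose closure lies within $\delta$ of $\Pi'$. Set $r := r_2+\delta/2$ and
$$ \Phi(z) := \big(z_1 + (z_2/r)^N, \ z_2, \dots, z_d\big),$$
$$ V^- := \Ob \cap \{|\Phi_1|<r_1+\delta\}, \qquad V^+ := \Ob \cap \{|\Phi_1|>r_1-\delta\}.$$
For $N \gg 0$ the map $\Phi$ is close to the identity on $\Pi$, so that $\Pi \subset V^-$.
Moreover, on $V^-$ we have
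\begin{equation}\label{bound}
|z_2| \leq r\,(r_1+R+2\delta)^{1/N} < r_2+\delta .
\end{equation}
Hence $\Phi(V^-) \subset U$ and $\Phi(V^+ \cap V^-) \subset L$.

Having fixed $N$, we apply Lemma \ref{patch} to $g^-(z,v) := \tf(\Phi(z),v)$ and
$g^+(z,v) := G(\Phi(z),v)$, with $G$ close enough to $\tf$, and we put $f' := g(\cdot,0)$. On
$\Pi$ we have $f' = \tf(\Phi,\alpha^-(\cdot,0))$, which is close to $f$. By (\ref{bound}), the
points of $\Pi'$ with $|z_2|=R$ lie in $V^+$, where $f'$ takes its values in $G(M) \subset X^0$.

\hfill $Q.E.D.$ for Theorem \ref{criterion}

\bigskip

\Proof of THEOREM \ref{main}.

\medskip
Step I) {\em An elliptic surface with one multiple fibre.}

\medskip
Let $J \to \PP^1$ be the rational elliptic surface given by a general pencil of plane cubics. It
has a section, its singular fibres are $12$ nodal cubics, and we may assume that the fibre over
$\infty$ is smooth. Let $h : H \to \PP^1$ be a logarithmic transform of order $6$ along this
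fibre (\cite{bhpv}, V.13). Thus $h^*(\infty) = 6E$, and over $\C$ the fibrations $H$ and $J$ are
biholomorphic.

The Euler number of $H$ is $12$, so $\chi(\hol_H)=1$, and the canonical bundle formula gives
$K_H = -E$. Hence $p_g(H)=q(H)=0$, and $H$ is projective (it is a Halphen surface).

Let $H^0 \subset h^{-1}(\C)$ be the complement of the $12$ nodes. Via $J$, it is a holomorphic
family over $\C$ of connected Lie groups (elliptic curves, or $\C^*$). Their Lie algebras form
a line bundle on $\C$, which is trivial. The exponential map is therefore a surjective local
biholomorphism
$$ \operatorname{Exp} : \C \times \C \to H^0, \qquad h(\operatorname{Exp}(c,\zeta)) = c .$$

\medskip
Step II) {\em A family of singular threefolds.}

\medskip
Let $\SSS$ and $\Ga$ be as in section \ref{surfaces}, and let $\sigma_0$ be a section of
$\hol(\Ga)$ with divisor $\Ga$. By Lemma \ref{free} and Bertini's theorem, a general section
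$\sigma_1$ of $\hol(\Ga)$ on $S_0$ has a smooth divisor $\Theta$, transversal to $\Ga$ and
missing its crossing points. Since $\Ga\cdot A_i = \Ga \cdot B_i=0$, the curve $\Theta$ is
disjoint from the $A_i$ and the $B_i$.

As $H^1(S_0,\hol(\Ga))=0$, the section $\sigma_1$ extends to $\SSS$ over a small disk
$T \ni 0$, to which we restrict from now on. Set $\psi := \sigma_1/\sigma_0$, and let $\psi_t$ be
its restriction to $S_t$. The regular function $\psi_0$ on $S_0 \setminus \Ga$ has finitely many
critical values. Adding a constant to $h$, we may assume that none of them is a critical value of
$h$.

Write $h = \tau_1/\tau_0$, where $\tau_0,\tau_1$ are sections of $h^*\hol(1)$ without common
zeros and $\operatorname{div}\tau_0 = 6E$. Define
$$ \Y := \{ \sigma_0\, \tau_1 = \sigma_1\, \tau_0\} \subset \SSS \times H ,$$
with fibres $Y_t \subset S_t \times H$. Over $S_t \setminus \Ga$, the hypersurface $Y_t$ is the
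fibre product $\{(p,q) \mid \psi_t(p) = h(q)\}$. This is flat over $S_t \setminus \Ga$ with
integral fibres, hence it is integral. The part of $Y_t$ lying over $\Ga$ has dimension $2$.
Thus $Y_t$ is an integral threefold.

\medskip
Step III) {\em Simultaneous resolution.}

\medskip
We show that near each point $(p,q) \in Y_0$ the family $\Y \to T$ is analytically a product.

If $p \notin \Ga$, the differentials of $\psi_0$ at $p$ and of $h$ at $q$ do not both vanish. So
$\Y \to T$ is a submersion at $(p,q)$.

If $p \in \Ga$, there are local coordinates $(x_1,x_2,t)$ on $\SSS$ in which $\psi$ is a unit times
$x_1^{a}x_2^{b}$, where $a,b$ are integers and $a<0$. Multiplying $x_1$ by an $a$-th root of the
unit, we may assume that $\psi = x_1^ax_2^b$. The local equation of $\Y$ is obtained by clearing
denominators in $\tau_1 = \psi\tau_0$, and it does not involve $t$.

By properness, after shrinking $T$ the same holds at each point of $\Y$.

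We use now functorial resolution of complex spaces (\cite{kol}, Theorem 3.45). It is projective
over compact sets, it is an isomorphism over the smooth locus, and it commutes with smooth
morphisms. Let $\X \to \Y$ be this resolution. Over an open set of the form $V \times T'$ it is the
product of the resolution of $V$ with $T'$. Hence, shrinking $T$ once more, $\X \to T$ is smooth
and projective, and each $X_t \to Y_t$ is a resolution. We let
$$ \pi : X_t \to Y_t \to S_t \xrightarrow{\ u\ } \PP^1$$
be the composite morphism.

\medskip
Step IV) {\em For $t \neq 0$, $X_t$ is Oka.}

\medskip
With $S^0_t$ as in Lemma \ref{chart}, set
$$ X^0_t := \{(p,q) \in S^0_t \times H^0 \mid \psi_t(p) = h(q)\}.$$
Since $h$ is a submersion on $H^0$, this Zariski open set of $Y_t$ lies in the smooth locus of $\Y$.
So it is also a Zariski open set of $X_t$. The map
$$ S^0_t \times \C \to X^0_t, \qquad
(p,\zeta) \mapsto \big(p, \operatorname{Exp}(\psi_t(p),\zeta)\big),$$
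is a base change of $\operatorname{Exp}$, hence a surjective local biholomorphism. By Lemma
\ref{chart} we obtain a surjective local biholomorphism $\C^3 \to X^0_t$. Thus $X^0_t$ is strongly
dominable, and $X_t$ is Oka by Theorem \ref{criterion}.

\medskip
Step V) {\em The fibre $X_0$.}

\medskip
We claim that $d\pi$ vanishes at each point of $X_0$ lying over $u_1, \dots, u_5$.

Otherwise $\pi$ has a local holomorphic section at some $u_i$, and we can choose it so that its
projection $\gamma$ to $S_0$ is not contained in $\Ga$. Let $\gamma'$ be its projection to $H$. Then
$$ (\sigma_0 \circ \gamma)\,(\tau_1 \circ \gamma') = (\sigma_1 \circ \gamma)\,(\tau_0 \circ \gamma').$$
By Lemma \ref{six}, $\gamma(u_i) \in A_i \cup B_i$. At this point $\sigma_0$ vanishes and $\sigma_1$
does not. Hence $\tau_0$ vanishes at $\gamma'(u_i)$, and $\tau_1$ does not. Comparing the orders at
$u_i$ we find
$$ \gamma \cdot \Ga = 6\, (\gamma' \cdot E),$$
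contradicting Lemma \ref{six}.

The orbifold $\PP^1$ with five points $u_i$ of order $2$ is hyperbolic. Let $\mu$ be its metric of
curvature $-1$; near $u_i$ it is comparable to $|u-u_i|^{-1/2}|du|$. Let $\varphi : \De \to X_0$ be
holomorphic, with $\pi\circ\varphi$ not constant. By the claim, $\pi \circ \varphi$ takes each value
$u_i$ only with multiplicity at least $2$. So $(\pi\circ\varphi)^*\mu$ is a continuous
pseudometric, which is smooth of curvature $-1$ where it is positive. By the Ahlfors--Schwarz
lemma it is bounded by the Poincar\'e metric of the same curvature. With this normalization, the
Kobayashi pseudodistance satisfies
$$ d_{X_0}(x,x') \geq d_\mu(\pi(x),\pi(x')),$$
which proves (2).

\medskip
Step VI) {\em The fundamental group.}

\medskip
All the $X_t$ are diffeomorphic, so we may take $t \neq 0$. On a general fibre of
$S_t \to \PP^1$, the function $\psi_t$ has exactly two poles, of orders $3$ and $2$. A general fibre of
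$\pi$ is birational to the pull back of $H$ by this function. It is thus an elliptic surface over
$\PP^1$, with non constant modulus and with exactly two multiple fibres, of multiplicities $2$ and
$3$. Such a surface is simply connected (\cite{f-m}, Chapter II).

Over each point of $\C$ there is a point of $X^0_t$, and there $\pi$ is a submersion. It follows
(\cite{nor}, Lemma 1.5) that the fundamental group of a general fibre maps onto that of
$\pi^{-1}(\C)$. The latter maps onto $\pi_1(X_t)$, which is therefore trivial.

\hfill $Q.E.D.$ for Theorem \ref{main}

\section{Remarks and questions.}

1) Theorem \ref{main} applies to every property which holds for projective Oka manifolds and fails in
the situation (2). Among these are dominability, strong dominability, and the existence of a Zariski
dense entire curve.

2) One can see how the entire maps are lost in the limit. In Lemma \ref{chart}, the lines
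$u=u_i$ of $\C^2$ are mapped to the curves $D_i$. These are the only reduced components of the
fibres (\ref{fibre}) along which $\psi_t$ has no pole, and they become triple for $t=0$.

3) The $k$-th powers $X_t^k$ are Oka for $t \neq 0$, while the entire curves of $X_0^k$ lie in the
fibres of a morphism onto $(\PP^1)^k$. So the codimension of their Zariski closures can be made
arbitrarily large.

\medskip
{\bf Question 1:} is the Oka property closed in smooth families of projective surfaces?

\medskip
{\bf Question 2:} is it closed in families of projective manifolds with numerically trivial
canonical class?

\section{Final remarks}

{\bf Note 1.} Theorem \ref{criterion} serves here as a tool, and we claim no priority for it. The
relation between strong dominability and the Oka property was raised in \cite{f-l}. The methods of
\cite{oai}, and other recent work on the localization of the Oka property, may overlap with our
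proof of the criterion. We use no result of \cite{oai}.

{\bf Note 2.} The two explicit dominating maps, namely the one of Lemma \ref{chart} and the
fibrewise exponential of an elliptic surface, are of the kind used by Buzzard and Lu in \cite{b-l}.

\end{document}
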